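\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\PRAM}{\mathsf{PRAM}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\poly}{poly}

\title{Sampling Planar Bipartite Perfect Matchings\\ and Arborescences in Parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
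\maketitle

\begin{abstract}
Perfect matchings of a planar graph can be counted in $\NC$, but the best known
parallel time for sampling one is $\widetilde O(n^{1/4})$, even for bipartite
graphs. We show that perfect matchings of weighted planar bipartite graphs can be
sampled in $\RNC$. The samples are exact, and the expected parallel time on inputs
of length $N$ is $O(\log^2 N)$. The same bound follows for domino and lozenge
tilings of arbitrary regions, non-intersecting lattice paths, and zero-field planar
ferromagnetic Ising models at every temperature.

The proof turns a correspondence of Kenyon and Sheffield into a parallel reduction
to sampling arborescences. Anari, Hu, Saberi, and Schild showed that arborescences
can be sampled in $\RNC$. We sharpen their theorem as well, with an exact sampler
for arbitrary weighted digraphs that runs in expected time $O(\log^2 N)$, the same
bound as for counting. Sampling perfect matchings of general planar graphs in
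$\RNC$ remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

For self-reducible problems, a polynomial-time counting algorithm yields a
polynomial-time sampler \cite{JVV86}. The reduction builds the sample one piece at
a time, and each piece changes the counts needed for the next. A fast
\emph{parallel} counting algorithm therefore does not automatically yield a fast
parallel sampler.

Anari, Hu, Saberi, and Schild \cite{AHSS21} studied this gap for structures that
are counted by determinants, and hence in $\NC$ \cite{Csa76}. They gave an $\RNC$
sampler for arborescences and asked for samplers for the other structures on their
list. That list now stands as follows.
\begin{itemize}
\item Weighted spanning trees and arborescences can be sampled in $\RNC$
  \cite{AHSS21}.
\item Determinantal point processes, including volume sampling, and Eulerian tours
  in digraphs can be approximately sampled in $\RNC$ \cite{AHLVXY23,ACV24}.
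\item For perfect matchings in planar graphs on $n$ vertices, the parallel time has
  been lowered to $\widetilde O(n^{1/2})$ \cite{ABTV23}, then
  $\widetilde O(n^{1/3})$ \cite{AGR24}, and then $\widetilde O(n^{1/4})$
  \cite{ABCHKLV25}. The question of sampling perfect matchings in parallel goes
  back to Mulmuley, Vazirani, and Vazirani \cite{MVV87}.
\item For non-intersecting lattice paths with general weights and terminals, we
  know of no earlier polylogarithmic bound.
\end{itemize}

In this paper we extend the theorem of \cite{AHSS21} to the bipartite case of the
third item, and to the fourth. Throughout, weights are positive rationals written
in binary, and $N$ is the length of the input.

\begin{theorem}\label{thm:matchings}
There is a parallel algorithm that, given a weighted planar bipartite graph with at
least one perfect matching, outputs a perfect matching $M$ with exactly the
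distribution
\[ \Prob[M]\propto\prod_{e\in M}w(e). \]
It uses $\poly(N)$ processors, and its running time is $O(\log^2N)$ both in
expectation and with high probability.
\end{theorem}

The graph may have any degrees and the weights may vary exponentially. In
particular, the theorem covers domino and lozenge tilings of arbitrary finite
regions, with or without holes.

We prove Theorem~\ref{thm:matchings} by a reduction to arborescences. Membership in
$\RNC$ follows from this reduction and \cite{AHSS21}, where the running time is an
unspecified polylogarithm. For the stated bound we strengthen that result.

\begin{theorem}\label{thm:arb}
There is a parallel algorithm that, given a weighted digraph with at least one
arborescence, outputs an arborescence $T$ with exactly the distribution
$\Prob[T]\propto\prod_{e\in T}w(e)$. The root may be left free, or prescribed to be
any vertex that is the root of some arborescence. The processor and time bounds are
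those of Theorem~\ref{thm:matchings}.
\end{theorem}

Any improvement of this time bound would also speed up directed reachability
(Remark~\ref{rem:reach}). Theorem~\ref{thm:matchings} has the following
consequences.

\begin{corollary}\label{cor:apps}
The following can be sampled exactly, within the same bounds.
\begin{enumerate}
\item Families of $|X|$ vertex-disjoint paths from $X$ to $Y$, weighted by the
  product of their edge weights, whenever such a family exists. Here $X$ and $Y$
  are disjoint vertex sets of equal size in a plane acyclic digraph in which the
  incoming edges at each vertex are consecutive, as in the usual directed lattices.
\item The zero-field ferromagnetic Ising model on a planar graph $(V,E)$, that is,
  $\sigma\in\{\pm1\}^V$ with
  $\Prob[\sigma]\propto\prod_{uv\in E}(1+t_{uv}\sigma_u\sigma_v)$, for any
  rationals $t_{uv}=\tanh J_{uv}\in(0,1)$.
\end{enumerate}
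\end{corollary}

One would like Theorem~\ref{thm:matchings} without the word ``bipartite''. We do
not prove this; see Section~\ref{sec:discussion}.

\subsection{Related Work and Techniques}

The polylogarithmic reductions from sampling to counting in \cite{AHLVXY23,ACV24}
need the covariance matrix to stay bounded under external fields. The edge
indicators of a random perfect matching violate this already on a long even cycle,
where one edge determines all the others. The planar matching algorithms of
\cite{ABTV23,AGR24,ABCHKLV25} instead sample the matching along a separator of size
$O(\sqrt n)$ and recurse, and the separator accounts for their polynomial running
times. For the ferromagnetic Ising model, Chen, Liu, Yin, and Zhang \cite{CLYZ25}
gave an $\RNC$ sampler on general graphs that needs nonzero external fields.

Our reduction rests on the relation between matchings and trees. Kenyon, Propp, and
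Wilson \cite{KPW00}, generalizing a bijection of Temperley, encoded arborescences
of planar digraphs as perfect matchings. Kenyon and Sheffield \cite{KS04} found a
converse: from a planar bipartite graph with generic weights they built a system of
line segments, called a T-graph, whose directed spanning forests encode the
matchings. They reached other weights by taking limits, and noted that Wilson's
algorithm then gives a sequential sampler. Section~\ref{sec:reduction} is a version
of their correspondence, and the key idea there, including the use of Euler's
formula to exclude cycles, is theirs. What we add is a form suited to parallel
computation: it uses one kernel vector, needs no geometry, and handles non-generic
weights exactly. To our knowledge, the consequence for parallel sampling has not
been drawn before.

Like \cite{AHSS21}, our arborescence sampler extracts first-visit edges from a
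random walk \cite{Ald90,Bro89}, and skips the parts of the walk that stay inside
covered regions \cite{KM09}. We also take from \cite{AHSS21} the ideas of forming
regions from edges of large stationary flow, of bounding the number of edge
traversals before a region is covered (which builds on \cite{BPS18}), and of
presampling answers to subproblems (which builds on \cite{Ten95}). We use a
different decomposition of the walk, and replace the recursive stitching of
transcripts by one shortest-path computation. Recursive calls are named by
fingerprints in the manner of Karp and Rabin \cite{KR87}.

The identities behind the Ising application are known. They are the representation
of two Ising models by bipartite matchings \cite{Dub11,BdT14}, and the recovery of
a single Ising model from it by a coupling due to Alcalde L\'opez, Heeney, and Lis
\cite{AHL26}. We include a short proof that uses an argument of Grimmett and Janson
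\cite{GJ09}.

\subsection{Overview of the Algorithm}

We first arrange that all black vertices have degree two or three, and delete one
of them. The signed biadjacency matrix of the remaining graph has a kernel vector.
After rescaling the weights by this vector, each black vertex of degree three has
two light edges and a heavy edge whose weight is their sum. A parity count shows
that every face but one lies between exactly one such pair of light edges. We let
the face point across one of the two, and sample an arborescence of the resulting
digraph on faces. The edges that are not crossed form a spanning tree, and the
matching is read off from it.

To sample an arborescence, we sort the edges by stationary flow and cut the random
walk recursively at its rarest edges. Only polynomially many recursive calls
matter, but which ones they are depends on the earlier calls. We let all calls with
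the same fingerprint share a random number. The whole recursion tree then folds
into a digraph of polynomial size, in which the calls that matter are found as
shortest paths. With high probability no two of them share a random number, and the
algorithm can check this.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. High probability means probability $1-O(N^{-c})$,
where the constant $c$ can be chosen freely at the cost of a larger polynomial
number of processors.

\subsection{Graph Theory Notations}

The graph under discussion has $n$ vertices and $m$ edges. Parallel edges are
allowed and loops are discarded. For an edge set $S$ we write
$w(S)=\prod_{e\in S}w(e)$. The two sides of a bipartite graph are called black and
white. An \emph{arborescence} rooted at $r$ is a spanning tree with all edges
directed towards $r$.

We use three standard facts about connected plane graphs. There are $m-n+2$ faces.
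If the graph is $2$-connected, every face is bounded by a cycle. Finally, an edge
set is a spanning tree if and only if the duals of the remaining edges form a
spanning tree of the dual graph.

\subsection{Random Walks and Arborescences}

Consider a strongly connected digraph with positive transition probabilities $p(e)$
and stationary distribution $\pi$. The \emph{flow} of $e=(x,y)$ is
$f(e)=\pi(x)p(e)$. The \emph{time reversal} is the walk that, from $y$, traverses
$e$ backwards with probability $f(e)/\pi(y)$.

\begin{theorem}[\cite{Ald90,Bro89}; see also \cite{AHSS21}]\label{thm:ab}
Run the time reversal from $r$, and for each $v\ne r$ record the edge by which $v$
is first entered. With their original directions, these edges form an arborescence
$T$ rooted at $r$, and $\Prob[T]\propto\prod_{e\in T}p(e)$.
\end{theorem}

We also need a standard occupation identity.

\begin{lemma}\label{lem:occupation}
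Start the walk at a fixed vertex, and let $\tau$ be a stopping time of finite mean
at which it is back at that vertex. Then each edge $e$ is traversed
$f(e)\,\Ex[\tau]$ times in expectation up to time $\tau$.
\end{lemma}
\begin{proof}
Let $z(x)$ be the expected number of departures from $x$. The edge $e=(x,y)$ is
traversed $z(x)p(e)$ times in expectation. Arrivals equal departures at every
vertex, so $z$ is an invariant measure. Its total mass is $\Ex[\tau]$, so
$z=\Ex[\tau]\,\pi$.
\end{proof}

\subsection{Parallel Algorithms}

Our model is the CREW $\PRAM$ with $O(\log N)$-bit words and fair random bits. The
following tasks are in $\NC^2$, and so take $O(\log^2N)$ time on $\poly(N)$
processors:
\begin{itemize}
\item sorting, iterated sums and products of rationals, and determinants and
  inverses of rational matrices \cite{Csa76,Coo85};
\item connected components, spanning trees, and planar embeddings
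  \cite{AM04,Rei08};
\item computing the total weight of the arborescences with a given root
  \cite{Tut48}, or of the perfect matchings of a planar bipartite graph
  \cite{Kas67,MSV04}.
\end{itemize}

An exact sampler that uses fair bits cannot in general have bounded running time,
so we use the following notion.

\begin{definition}
A randomized procedure is \emph{fast} if, for every constant $c$, it can be run on
$\poly(N)$ processors in time $O(\log^2N)+X$, where $X$ is a nonnegative integer
random variable with $\Ex[X]=O(N^{-c})$.
\end{definition}

A fast procedure meets the bounds of Theorem~\ref{thm:matchings}. Running
polynomially many fast procedures in parallel, or a constant number in sequence, is
again fast, since the variables $X$ at worst add up. Short inputs to subroutines
are padded to length $N$.

\begin{lemma}\label{lem:rejection}
If a fast procedure reports success with probability at least $1/6$, then there is
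a fast exact sampler for its output conditioned on success.
\end{lemma}
\begin{proof}
Run $N$ independent copies to completion and return the output of the successful
copy of least index. If all fail, which has probability at most $(5/6)^N$, start
again.
\end{proof}

In particular there are fast exact samplers for a uniform integer in a given range,
and for any explicitly listed rational distribution.

\section{Reduction to Arborescences}\label{sec:reduction}

In this section we deduce Theorem~\ref{thm:matchings} from the existence of a fast
exact sampler for arborescences.

\subsection{Preparing the Graph}

Embed the graph in the plane. Replace each black vertex, with edges
$e_1,\dots,e_d$ in cyclic order, by a path $b_1,u_1,b_2,\dots,u_{d-1},b_d$ of
unit-weight edges, and attach $e_i$ to the black vertex $b_i$. In a perfect
matching exactly one $b_i$ is matched off the path, and $i$ determines the matching
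on the path. So this step is a weight-preserving bijection on perfect matchings.
The new graph is simple, plane, and bipartite, and its black degrees are at most
three.

Next use counting to delete every edge that lies in no perfect matching. The
components can be sampled independently, and a component with two vertices is a
single edge. Let $G$ be any other component, and fix a black vertex $b_0$ of it.
The following properties are classical.

\begin{lemma}\label{lem:elementary}
The graph $G$ is $2$-connected, and $G-b_0-v$ has a perfect matching for every
white vertex $v$.
\end{lemma}
\begin{proof}
Suppose that $x$ is a cut vertex. Exactly one component of $G-x$ has odd size, and
$x$ is always matched into it. The edges from $x$ to the other components lie in no
perfect matching, a contradiction.

Let $X$ be a nonempty set of black vertices with $b_0\notin X$, and let $\Gamma(X)$
be its neighborhood. If $|\Gamma(X)|=|X|$, then every perfect matching pairs $X$
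with $\Gamma(X)$. No edge then leaves $X\cup\Gamma(X)$, contradicting connectivity.
Thus $|\Gamma(X)|\ge|X|+1$, and Hall's theorem applies to $G-b_0-v$.
\end{proof}

Use counting to sample the partner $v_0$ of $b_0$, and let $H=G-b_0$. It remains to
sample a perfect matching of $H-v_0$. The graph $H$ is connected. The faces of $G$
around $b_0$ merge into one face $o$ of $H$, and $v_0$ lies on $o$. The other faces
of $H$ are called \emph{inner}, and they are bounded by cycles. Let $B$ and $W$ be
the black and white vertices of $H$, so that $|W|=|B|+1$. Every vertex of $B$ has
degree two or three; let $B_3$ be the set of those of degree three. By Euler's
formula, the number of inner faces is
\begin{equation}\label{eq:faces}
(2|B|+|B_3|)-(2|B|+1)+1=|B_3|.
\end{equation}

\subsection{A Digraph on the Faces}

Choose signs $s(e)\in\{\pm1\}$ satisfying Kasteleyn's condition: their product
around an inner face of length $2k$ is $(-1)^{k+1}$. To find them in $\NC^2$, take
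a spanning tree of the dual rooted at $o$. Give an edge crossed by this tree the
product of the required values over all faces below it, and give every other edge
the sign $+1$.

Let $K$ be the $B\times W$ matrix with entry $s(e)w(e)$ for each edge $e=bv$, and
zeros elsewhere. If $v$ indexes the $j$th column, let $F(v)$ be $(-1)^j$ times the
determinant of $K$ without that column. Laplace expansion gives $KF=0$. We call the
weights \emph{generic} if $F$ has no zero entry, and assume this until
Section~\ref{sec:generic}. For an edge $e=bv$ set
\[ a(e)=s(e)w(e)F(v),\qquad \ell(e)=|a(e)|>0. \]

The numbers $a(e)$ sum to zero at every black vertex. At a black vertex of degree
two they therefore have opposite signs and equal absolute values. At $b\in B_3$,
two edges have the same sign; we call them \emph{light}. The third edge is
\emph{heavy}, and its value of $\ell$ is the sum of the other two. Let $\varphi(b)$
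be the face in the angle between the two light edges of $b$.

\begin{lemma}\label{lem:faces}
The map $\varphi$ is a bijection from $B_3$ to the inner faces.
\end{lemma}
\begin{proof}
Consider an inner face of length $2k$. Each white vertex on it contributes
$F(v)^2$ to the product of the $a(e)$ around the face, so this product has sign
$(-1)^{k+1}$. Pair up the edges of the face at its $k$ black vertices. If each pair
had opposite signs, the product would have sign $(-1)^k$. So some pair has equal
signs, and the face is $\varphi(b)$ for the corresponding $b$. Thus the image of
$\varphi$ contains all inner faces, and \eqref{eq:faces} finishes the proof.
\end{proof}

Define a digraph $D$ on the faces of $H$. For $b\in B_3$ with light edges $e$ and
$e'$, the face $\varphi(b)$ has two outgoing arcs. One crosses $e$ and has weight
$\ell(e')$, and the other crosses $e'$ and has weight $\ell(e)$.

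A \emph{selection} is a subgraph obtained from $H$ by deleting one light edge at
each $b\in B_3$. Its weight is the product of $\ell$ over the light edges that it
keeps. By Lemma~\ref{lem:faces}, choosing one arc out of each inner face and
deleting the crossed edges is a weight-preserving bijection onto selections. By
planar duality, the selection is a spanning tree exactly when the chosen arcs form
a spanning tree of the dual. Since every inner face has one chosen outgoing arc and
$o$ has none, this happens exactly when they form an arborescence rooted at $o$.

Let $T$ be a selection that is a spanning tree, and root it at $v_0$. Every black
vertex has degree two in $T$, and so has one child. Matching each black vertex to
its child gives a perfect matching $M(T)$ of $H-v_0$. It is the only one contained
in $T$, because a forest has at most one perfect matching. The next lemma is the
converse.

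\begin{lemma}\label{lem:acyclic}
Every selection $T$ that contains a perfect matching $M$ of $H-v_0$ is a spanning
tree.
\end{lemma}
\begin{proof}
A selection has $2|B|$ edges and $2|B|+1$ vertices, so it suffices to exclude
cycles. Suppose that $C$ is a cycle of $T$. Each black vertex of $C$ has both of
its $T$-edges on $C$, so $M$ matches the vertices of $C$ among themselves. In
particular $v_0\notin C$. Call the side of $C$ that does not contain $o$ its
inside. Since $v_0$ lies on $o$, it is not inside. Hence $M$ matches the vertices
strictly inside $C$ among themselves, and there are equally many of each color, say
$h$.

Let $h_3$ be the number of vertices of $B_3$ strictly inside $C$. Let $h'$ be the
number of vertices of $B_3$ on $C$ whose third edge is inside. Counting by black
endpoints, $H$ has $2h+h_3+h'$ edges strictly inside $C$. The part of $H$ on or
inside $C$ is connected, so by Euler's formula the number of faces inside $C$ is
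\[ (|C|+2h+h_3+h')-(|C|+2h)+1=h_3+h'+1. \]
By Lemma~\ref{lem:faces}, each of these faces is $\varphi(b)$ for some $b\in B_3$.
The light edge deleted at $b$ borders $\varphi(b)$ and is not on $C$, so it is
inside $C$. Thus $b$ is one of the $h_3+h'$ vertices counted above. There are too
few such vertices, a contradiction.
\end{proof}

\begin{proposition}\label{prop:correspondence}
For generic weights, $D$ has an arborescence rooted at $o$. If one is drawn with
probability proportional to its weight, and $T$ is the corresponding selection,
then $\Prob[M(T)=M]\propto w(M)$ over the perfect matchings $M$ of $H-v_0$.
\end{proposition}
\begin{proof}
Fix $M$, and let $e_b$ be its edge at $b$. By Lemma~\ref{lem:acyclic}, the trees
with $M(T)=M$ are exactly the selections containing $M$. In such a selection, a
light edge $e_b$ must be kept, which contributes $\ell(e_b)$. If $e_b$ is heavy,
either light edge can be kept, and the two contributions sum to $\ell(e_b)$. The
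total weight of these selections is therefore $\prod_{b\in B_3}\ell(e_b)>0$. At a
black vertex of degree two, $\ell(e_b)$ does not depend on $M$. So the total weight
is proportional to
\[ \prod_{b\in B}\ell(e_b)=w(M)\prod_{v\in W\setminus\{v_0\}}|F(v)|, \]
and the last product does not depend on $M$.
\end{proof}

\subsection{Removing the Genericity Assumption}\label{sec:generic}

Cancellation can make an entry of $F$ vanish. Algorithm~\ref{alg:trial} perturbs
the weights to avoid this, and undoes the perturbation by rejection.

\begin{algorithm}[ht]
\caption{One attempt to sample a perfect matching of $H-v_0$}\label{alg:trial}
For each edge $e$, draw $z_e\in[2n^2]$ uniformly and set
  $w'(e)\gets w(e)\,(1+z_e/(2n^3))$\;
Compute $F$ for the weights $w'$, and fail if it has a zero entry\;
Build $D$ and sample an arborescence rooted at $o$\;
Delete the crossed edges from $H$ to get $T$, and set $M\gets M(T)$\;
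Return $M$ with probability $w(M)/w'(M)$, and fail otherwise\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:matchings}]
Each $F(v)$ is a polynomial of degree at most $n$ in the edge weights. Its
monomials correspond to the perfect matchings of $H-v$, so it is nonzero by
Lemma~\ref{lem:elementary}. By the Schwartz--Zippel lemma, it vanishes at $w'$ with
probability at most $n/(2n^2)$. Hence $w'$ is generic with probability at least
$1/2$. The last line accepts with probability at least $(1+1/n)^{-n}>1/3$, so an
attempt succeeds with probability at least $1/6$.

For each fixed generic $w'$, Proposition~\ref{prop:correspondence} shows that $M$
is returned with probability proportional to $w'(M)\cdot w(M)/w'(M)=w(M)$. So the
output conditioned on success has the required distribution. The preprocessing and
all deterministic steps are in $\NC^2$, and the arborescence sampler constructed
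below is fast. Lemma~\ref{lem:rejection} completes the proof.
\end{proof}

\section{Walk Decomposition}\label{sec:decomposition}

We turn to Theorem~\ref{thm:arb}, and assume $n\ge2$. The first steps follow
\cite{AHSS21}. If the root $r$ is not prescribed, sample it by counting. Replace
the edges out of $r$ by one edge to every other vertex. This makes the digraph
strongly connected and does not change the arborescences rooted at $r$. Normalize
the outgoing weights of each vertex to sum to one, which multiplies the weights of
all these arborescences by the same factor. Then compute the time reversal.

By Theorem~\ref{thm:ab}, it remains to sample the first-visit edges of a walk
started at $r$. From now on, all edges, probabilities $p$, and flows $f$ refer to
this reversed walk.

Number the edges $e_k=(x_k,y_k)$ so that $f(e_1)\le\dots\le f(e_m)$. Let
$E_k=\{e_k,\dots,e_m\}$, with $E_{m+1}=\emptyset$. Let $C_k(u)$ be the vertex set
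of the component of $u$ in $(V,E_k)$, ignoring directions.

For $k\ge2$, let $g_k(u,v)$ be the total weight of all walks from $u$ to $v$ in
$E_k$. The weight of a walk is the product of $p$ over its steps, and the empty
walk is included when $u=v$. If $P_k$ is the transition matrix restricted to $E_k$,
then $g_k=\sum_{j\ge0}P_k^j=(I-P_k)^{-1}$. The series converges because the random
walk eventually uses $e_1$ from every start. All the $g_k$ and $C_k$ can be
computed at once in $\NC^2$.

\begin{definition}
For $2\le k\le m+1$ and $g_k(u,v)>0$, a \emph{piece of type} $(u,v,k)$ is a walk
from $u$ to $v$ in $E_k$, drawn with probability proportional to its weight. A
piece of type $(u,*,1)$ is the infinite random walk from $u$. The \emph{region} of
a type $(u,v,k)$ is $C_k(u)$.
\end{definition}

Set $\rho(u,*,1)=1$, and for $2\le k\le m$ set
\[ \rho(u,v,k)=\frac{g_{k+1}(u,x_k)\,p(e_k)\,g_k(y_k,v)}{g_k(u,v)}. \]

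\begin{lemma}\label{lem:split}
A piece of type $(u,v,k)$ with $k\le m$ uses $e_k$ with probability $\rho(u,v,k)$.
Given that it does, the parts before and after its first use of $e_k$ are
independent pieces of types $(u,x_k,k+1)$ and $(y_k,v,k)$. Given that it does not,
it is a piece of type $(u,v,k+1)$.
\end{lemma}
\begin{proof}
For $k\ge2$, cutting at the first use of $e_k$ is a bijection from the walks that
use $e_k$ to pairs of walks of the two stated kinds. The weight of the walk is
$p(e_k)$ times the product of the weights of the parts. The walks that avoid $e_k$
are exactly those in $E_{k+1}$. For $k=1$, each walk from $u$ to $x_1$ in $E_2$ is
the initial part with probability $p(e_1)$ times its weight, and the strong Markov
property gives the rest.
\end{proof}

Algorithm~\ref{alg:explore} applies this lemma recursively. It keeps a global set
$R$ of visited vertices, initially $\{r\}$, and begins with
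$\texttt{Explore}(1;r,*,1)$. The first argument numbers the calls as nodes of a
binary tree.

\begin{algorithm}[ht]
\caption{$\texttt{Explore}(i;u,v,k)$}\label{alg:explore}
\lIf{$C_k(u)\subseteq R$}{\textbf{return}}
Decide to \emph{split} with probability $\rho(u,v,k)$\;
\eIf{the call splits}{
  $\texttt{Explore}(2i;u,x_k,k+1)$\;
  Report $e_k$: if $y_k\notin R$, record $e_k$ and add $y_k$ to $R$\;
  $\texttt{Explore}(2i+1;y_k,v,k)$\;
}{
  $\texttt{Explore}(2i;u,v,k+1)$\;
}
\end{algorithm}

A call is \emph{expanded} if it gets past the first line. Every call has $u\in R$,
so calls with $k=m+1$ are never expanded. A call can split only if $x_k$ is
reachable from $u$ in $E_{k+1}$. Hence regions are \emph{nested}: the region of a
call contains the regions of its children and the endpoints of any edge it reports.

\begin{proposition}\label{prop:explore}
Algorithm~\ref{alg:explore} halts almost surely, and the recorded edges are
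distributed as the first-visit edges of the random walk from $r$.
\end{proposition}
\begin{proof}
Draw the infinite walk and give it to the first call. Let each expanded call split
exactly when its piece uses $e_k$, and pass the parts on to its children. By
Lemma~\ref{lem:split} and induction, given the decisions made so far, the pieces
waiting to be processed are independent and have their stated types. So the
decisions have the same distribution as in the algorithm.

A piece stays within its region, so a call that is not expanded skips no first
visit. It follows that at each call, $R$ is the set of vertices visited by the walk
up to the start of the current piece. The recorded edges are thus the first-visit
edges. A finite piece leads to finitely many calls, and once the walk has covered
$V$ no further call is expanded.
\end{proof}

\section{Parallel Sampling}\label{sec:sampling}

We now simulate Algorithm~\ref{alg:explore} in parallel when it expands few calls.
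The simulation has two parameters $S$ and $L$, both polynomial in $N$.

\subsection{Sharing Random Numbers}

Let $Q$ be a common denominator of the numbers $\rho(u,v,k)$; it has polynomially
many bits. Choose $q$ uniformly among the first $L$ primes, and draw
$U_0,\dots,U_{q-1}$ independently and uniformly from $\{0,\dots,Q-1\}$.

The \emph{reference run} is the following execution of
Algorithm~\ref{alg:explore}. An expanded call $i$ takes the number
$U=U_{i\bmod q}$ if no earlier call has taken that entry, and draws a fresh uniform
$U$ otherwise. It splits if $U<Q\rho(u,v,k)$. No random number is used twice. So
for every fixed $q$, the reference run has exactly the distribution of
Algorithm~\ref{alg:explore}. Our sampler always returns its output.

Let $I$ be the set of numbers of the expanded calls. The run is \emph{good} if
$|I|\le S$ and the elements of $I$ are distinct modulo $q$.

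\begin{lemma}\label{lem:collision}
The probability that $|I|\le S$ and the run is not good is at most $S^3/L$.
\end{lemma}
\begin{proof}
The distribution of $I$ is the same for every $q$, so $I$ is independent of $q$.
If $|I|\le S$, every element of $I$ has depth less than $S$ and is therefore less
than $2^S$. There are at most $S^2$ differences of distinct elements, and each has
at most $S$ prime factors.
\end{proof}

Define a tree $\T$ by running the recursion without the test in its first line,
with node $i$ always using $U_{i\bmod q}$. Nodes of depth $S$ and nodes with
$k=m+1$ are leaves. Regions in $\T$ are nested as before. The \emph{state} of node
$i$ consists of its depth, its type, and $i\bmod q$. The state of a node determines
the states of its children. Although $\T$ can be exponentially large, there are
only polynomially many states.

Call a node \emph{leading} if it has the smallest number among the nodes of $\T$
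with its state. The parent of a leading node is leading, since a smaller node in
the parent's state would have a smaller child in the same state. Let $A$ be the set
of leading nodes that are not leaves.

\begin{lemma}\label{lem:leading}
The nodes of $A$, with their states, can be listed in $O(\log^2N)$ time.
\end{lemma}
\begin{proof}
Form a layered digraph on the states. A state of depth $d$ that is not a leaf has
an arc of length $0$ to the state of its left child. If it splits, it also has an
arc of length $2^{S-d-1}$ to the state of its right child. Paths from the root
state correspond to nodes of $\T$, and the path of a node $i$ of depth $d$ has
length $(i-2^d)2^{S-d}$. So the distances from the root state give the leading
nodes. They can be computed by $O(\log S)$ squarings of a matrix in the $(\min,+)$
semiring. The entries have $O(S)$ bits, and a minimum is found by comparing all
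pairs, so each squaring takes $O(\log N)$ time.
\end{proof}

\begin{lemma}\label{lem:contained}
If the reference run is good, then $I\subseteq A$.
\end{lemma}
\begin{proof}
A good run draws no fresh numbers and expands no call of depth $S$. Its expanded
calls are therefore nodes of $\T$ that are not leaves. Suppose that $i\in I$ has
the same state as a node $j<i$, and let $C$ be their common region. The two nodes
have the same depth, so $j$ and all its ancestors precede $i$ in preorder. Their
regions all contain $C$. Since $i$ is expanded and $R$ only grows, we have
$C\not\subseteq R$ at all times up to the call $i$. By induction from the root,
every ancestor of $j$ is expanded, and so is $j$. But $j\equiv i\pmod q$, so the
run is not good.
\end{proof}

\subsection{Extracting First-Visit Edges}

Let $A^+$ consist of $A$ and the children of its nodes. This is an explicit tree of
polynomial size. The \emph{trial run} traverses $A^+$ as Algorithm~\ref{alg:explore}
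would, except that it expands exactly the nodes of $A$, with the decisions they
have in $\T$. Let $R_i$ be its visited set on reaching node $i$. Call $i\in A^+$
\emph{live} if its region is not contained in $R_i$. We \emph{accept} the trial run
if all live nodes lie in $A$ and are distinct modulo $q$.

The trial run need not be performed sequentially. A splitting node $j$ reports its
edge just before the call $2j+1$. So $R_i$ consists of $r$ and the heads of the
edges of those splitting nodes $j\in A$ for which $2j+1$ equals or precedes $i$ in
preorder. Preorder is the lexicographic order on binary expansions. Thus all the
sets $R_i$, the recorded edges, and the acceptance test can be computed in
$O(\log^2N)$ time.

\begin{lemma}\label{lem:verify}
If the trial run is accepted, it records the same edges as the reference run. If
the reference run is good, the trial run is accepted.
\end{lemma}
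\begin{proof}
Follow the two runs together. Suppose that they reach a node $i\in A^+$ with the
same recorded edges, so that $R=R_i$. The reference run expands $i$ exactly when
$i$ is live.

If $i$ is not live, then by nesting none of its descendants is live, and the trial
run records nothing in the subtree of $i$. The runs still agree after this subtree.
If $i$ is live, lies in $A$, and has a residue not used before, then both runs make
the same decision at $i$.

So the runs agree, and the calls expanded by the reference run are exactly the live
nodes, until the reference run expands a node that lies outside $A$ or repeats a
residue. That node would be live, so this cannot happen if the trial run is
accepted. By Lemma~\ref{lem:contained}, it cannot happen if the reference run is
good either. In that case the set of live nodes is $I$, and the test is passed.
\end{proof}

The sampler is now complete. It computes the trial run and returns its recorded
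edges if it is accepted. Otherwise it performs the reference run sequentially, with
the same $q$ and $U_0,\dots,U_{q-1}$. By Lemma~\ref{lem:verify} and
Proposition~\ref{prop:explore}, the output is exact for all choices of $S$ and $L$.

\section{Exploration Time}\label{sec:exploration}

It remains to show that $|I|$ is polynomial, whatever the weights. This is where
the order of the edges matters. Let $H_k(x,y)$ be the expected number of traversals
of $e_k$ by a walk started at $x$ and stopped on reaching $y$.

\begin{lemma}\label{lem:commute}
If $e=(x,y)\in E_k$, then $H_k(x,y)+H_k(y,x)\le1$.
\end{lemma}
\begin{proof}
Start at $x$, and let $\tau$ be the first return to $x$ after a visit to $y$. The
edge $e$ is traversed at most once by time $\tau$: a traversal ends the trip to
$y$, and the trip back has no departure from $x$. Lemma~\ref{lem:occupation} gives
$f(e)\Ex[\tau]\le1$. Applying the same lemma to $e_k$,
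\[ H_k(x,y)+H_k(y,x)=f(e_k)\,\Ex[\tau]\le f(e_k)/f(e)\le1. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:size}
For every integer $j\ge1$, we have $\Prob[\,|I|>3nm^2j\,]\le m2^{-j}$.
\end{lemma}
\begin{proof}
Couple the run with the walk as in Proposition~\ref{prop:explore}. Let $Y_k$ be the
number of traversals of $e_k$ after which $C_k(y_k)$ still has an unvisited vertex.
An expanded right child with third coordinate $k$ comes immediately after such a
traversal, so there are at most $Y_k$ of them. Every expanded call is reached from
the root or from an expanded right child by moving to left children only. Each such
move increases $k$, so
\[ |I|\le m\Bigl(1+\sum_{k=1}^mY_k\Bigr). \]

Fix $k$. Take a spanning tree of $C_k(y_k)$ made of edges of $E_k$, ignoring
directions, and a tour from $y_k$ that crosses each tree edge once in each
direction. Start the walk at $y_k$ and wait for it to reach the vertices of the
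tour in order. By Lemma~\ref{lem:commute} and the strong Markov property, it
traverses $e_k$ at most $n-1$ times in expectation while doing so. By Markov's
inequality, a walk from $y_k$ covers $C_k(y_k)$ by its $2n$th traversal of $e_k$
with probability at least $1/2$.

The walk is at $y_k$ after every traversal of $e_k$. We apply the last bound to
consecutive blocks of $2n$ traversals following the first one, and get
$\Prob[Y_k>2nj]\le2^{-j}$. A union bound over $k$ and the inequality
$m(1+2nmj)\le3nm^2j$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arb}]
Exactness was shown in Section~\ref{sec:sampling}, and all steps other than the
sequential reference run are fast. That run needs only the residues of the call
numbers, and takes time $O(N^{c_0}|I|)$ for an absolute constant $c_0$. It is
performed only when it is not good. By Lemma~\ref{lem:collision}, its contribution
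to the expected time is at most
\[ O(N^{c_0})\Bigl(\Ex\bigl[\,|I|\cdot\mathbf 1_{|I|>S}\bigr]+S^4/L\Bigr). \]
Take $S=3nm^2N$ and $L=S^4N^{c_0+c}$. By Lemma~\ref{lem:size} the expectation is at
most $\poly(N)2^{-N}$, so the whole expression is $O(N^{-c})$. The sampler is
therefore fast.
\end{proof}

\begin{remark}\label{rem:reach}
One random arborescence decides whether $s$ can reach $t$ in a digraph. Add an edge
from every other vertex to $s$, and give all edges weight $1$. Then add a special
edge from $s$ to $t$ of weight $2^{-(m+n+2)}$. An arborescence rooted at $t$ can
avoid the special edge if and only if $s$ reaches $t$ in the original digraph. The
arborescences that use it have total weight at most $1/4$. So the sample avoids it
with probability at least $4/5$ if $s$ reaches $t$, and never otherwise.
\end{remark}

\section{Lattice Paths and the Ising Model}\label{sec:applications}

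Each part of Corollary~\ref{cor:apps} reduces to sampling a perfect matching of a
planar bipartite graph. The reduction for paths is standard.

\begin{proof}[Proof of Corollary~\ref{cor:apps}, part 1]
Split each vertex $v$ into a white vertex $v^{\mathrm{in}}$ and a black vertex
$v^{\mathrm{out}}$, joined by an edge of weight $1$. Replace each edge $(u,v)$ by
an edge $u^{\mathrm{out}}v^{\mathrm{in}}$ of the same weight. The result is planar
because incoming edges are consecutive. Delete $x^{\mathrm{in}}$ for $x\in X$ and
$y^{\mathrm{out}}$ for $y\in Y$.

A perfect matching now corresponds to a set of original edges in which each vertex
of $X$ has just one edge, outgoing, and each vertex of $Y$ has just one edge,
incoming. Every other vertex has either one edge of each kind or none. Since the
digraph is acyclic, these sets are exactly the required path families, and the
weights agree.
\end{proof}

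When the terminals can be paired in only one way, as in the usual applications of
the Lindstr\"om--Gessel--Viennot lemma, this samples non-intersecting paths between
specified terminals.

For the Ising model we may assume that $G=(V,E)$ is a connected plane graph with at
least one edge. Put
\[ \alpha_e=\frac{1-t_e^2}{1+t_e^2},\qquad \beta_e=\frac{2t_e}{1+t_e^2},
   \qquad\text{so that}\quad \alpha_e^2+\beta_e^2=1. \]
Write $\alpha(S)$ and $\beta(S)$ for the products over an edge set $S$. A
\emph{cut} is the set of edges whose ends differ under some $\tau\in\{\pm1\}^V$. An
edge set is \emph{even} if every vertex has even degree in it.

\begin{lemma}\label{lem:pairs}
There is a fast exact sampler for pairs $(\kappa,\eta)$ of disjoint edge sets, with
$\kappa$ a cut and $\eta$ even, where
$\Prob[\kappa,\eta]\propto\alpha(\kappa)\beta(\eta)$.
\end{lemma}
\begin{proof}
We use the graph of \cite{Dub11,BdT14}. A \emph{corner} of $G$ is the angle between
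two consecutive edges at a vertex. Draw a thin rectangle along each edge $e$, with
a vertex on each side of $e$ near each of its ends. The two short sides cross $e$
and have weight $\alpha_e$, and the two long sides have weight $\beta_e$. Each
corner of $G$ contains two rectangle vertices; join them by a \emph{link} of weight
$1$. The faces of the new plane graph are the rectangles, a face of length
$2\deg(v)$ for each vertex $v$, and a face of twice the length of each face of $G$.
So the new graph is bipartite. Sample a perfect matching of it.

Label a corner $+1$ if its link is used and $-1$ otherwise. In the rectangle of
$e$, the vertices not covered by links are one of the following:
\begin{itemize}
\item none, with weight $1$, or all four, with total weight
  $\alpha_e^2+\beta_e^2=1$;
\item the ends of a short side, with weight $\alpha_e$, in which case we put $e$ in
  $\kappa$;
\item the ends of a long side, with weight $\beta_e$, in which case we put $e$ in
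  $\eta$.
\end{itemize}
The label changes when we cross $e$ exactly if $e\in\eta$, and it changes when we
move along $e$ exactly if $e\in\kappa$. Going around each vertex shows that $\eta$
is even, and going around each face shows that $\kappa$ is a cut.

Conversely, take such a disjoint pair. Choose signs $\tau$ on the vertices that
change exactly along $\kappa$, and signs $\tau^*$ on the faces that change exactly
across $\eta$. Label a corner at vertex $v$ in face $\phi$ by $\tau_v\tau^*_\phi$.
This labeling and its negative give $(\kappa,\eta)$, and by connectivity no other
labeling does. So the matchings that give $(\kappa,\eta)$ have total weight
$2\alpha(\kappa)\beta(\eta)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}, part 2]
Sample $(\kappa,\eta)$ by Lemma~\ref{lem:pairs}. Form $\omega$ from $\eta$ by
adding each $e\notin\kappa\cup\eta$ independently with probability $\beta_e$. Give
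each of the $c(\omega)$ components of $(V,\omega)$ an independent uniform sign, and
let $\sigma$ be the resulting spins.

The set $\omega$ has $2^{|\omega|-n+c(\omega)}$ even subsets. So for $\omega$
disjoint from $\kappa$, and $\sigma$ constant on its components,
\[ \Prob[\kappa,\omega,\sigma]\propto
   \alpha(\kappa)\prod_{e\in\omega}2\beta_e
   \prod_{e\notin\kappa\cup\omega}(1-\beta_e). \]
Summing over $\omega$ gives
\[ \Prob[\kappa,\sigma]\propto
   \alpha(\kappa)\prod_{uv\notin\kappa}(1+\beta_{uv}\sigma_u\sigma_v). \]
Let $\tau$ be a uniform choice between the two sign vectors with cut $\kappa$, and
put $\sigma'_v=\sigma_v\tau_v$. For $e=uv$, the quantity
\[ \frac{(1+t_e\sigma_u\sigma_v)(1+t_e\sigma'_u\sigma'_v)}{1+t_e^2} \]
equals $\alpha_e$ if $e\in\kappa$, and $1+\beta_e\sigma_u\sigma_v$ otherwise. Hence
$\sigma$ and $\sigma'$ are two independent samples of the Ising model.
\end{proof}

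\section{Discussion and Open Problems}\label{sec:discussion}

Arborescences and planar bipartite perfect matchings can be sampled exactly within
the $O(\log^2N)$ time bound known for counting them. The main problem left from the
list in \cite{AHSS21} is the non-bipartite case, for which we do not improve the
bound of \cite{ABCHKLV25}.

\begin{question}
Can perfect matchings of every planar graph be sampled in $\RNC$?
\end{question}

A kernel vector is still available, since a skew-symmetric matrix of odd order is
singular. However, our argument makes one choice at each black vertex and needs
every edge to have exactly one black endpoint. We know of no substitute for this
when there are odd faces. Section~\ref{sec:applications} avoids the issue for the
Ising model by taking two copies. With couplings of both signs some $\beta_e$ are
negative, so planar spin glasses are a natural test case.

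We have made no effort to limit the number of processors, which is a large
polynomial.

\begin{question}
Can arborescences be sampled in polylogarithmic time with total work within
polylogarithmic factors of one determinant computation?
\end{question}

\begin{thebibliography}{99}
\small

\bibitem{AHL26} T.~Alcalde L\'opez, L.~Heeney, and M.~Lis.
The Ising magnetisation field and the Gaussian free field.
arXiv:2602.05886, 2026.

\bibitem{Ald90} D.~Aldous.
The random walk construction of uniform spanning trees and uniform labelled trees.
\emph{SIAM J. Discrete Math.} 3, 1990.

\bibitem{AM04} E.~Allender and M.~Mahajan.
The complexity of planarity testing.
\emph{Inform. and Comput.} 189, 2004.

\bibitem{ABCHKLV25} N.~Anari, C.~Baronio, CJ~Chen, A.~Haqi, F.~Koehler, A.~Li, and
T.-D.~Vuong. Parallel sampling via autospeculation. arXiv:2511.07869, 2025.

\bibitem{ABTV23} N.~Anari, C.~Burgess, K.~Tian, and T.-D.~Vuong.
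Quadratic speedups in parallel sampling from determinantal distributions.
\emph{SPAA}, 2023.

\bibitem{ACV24} N.~Anari, S.~Chewi, and T.-D.~Vuong.
Fast parallel sampling under isoperimetry. \emph{COLT}, 2024.

\bibitem{AGR24} N.~Anari, R.~Gao, and A.~Rubinstein.
Parallel sampling via counting. \emph{STOC}, 2024.

\bibitem{AHSS21} N.~Anari, N.~Hu, A.~Saberi, and A.~Schild.
Sampling arborescences in parallel. \emph{ITCS}, 2021. arXiv:2012.09502.

\bibitem{AHLVXY23} N.~Anari, Y.~Huang, T.~Liu, T.-D.~Vuong, B.~Xu, and K.~Yu.
Parallel discrete sampling via continuous walks. \emph{STOC}, 2023.

\bibitem{BPS18} L.~Boczkowski, Y.~Peres, and P.~Sousi.
Sensitivity of mixing times in Eulerian digraphs.
\emph{SIAM J. Discrete Math.} 32, 2018.

\bibitem{BdT14} C.~Boutillier and B.~de Tili\`ere.
Height representation of XOR-Ising loops via bipartite dimers.
\emph{Electron. J. Probab.} 19, 2014.

\bibitem{Bro89} A.~Broder. Generating random spanning trees. \emph{FOCS}, 1989.

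\bibitem{CLYZ25} X.~Chen, H.~Liu, Y.~Yin, and X.~Zhang.
Efficient parallel Ising samplers via localization schemes.
arXiv:2505.05185, 2025.

\bibitem{Coo85} S.~Cook.
A taxonomy of problems with fast parallel algorithms.
\emph{Inform. and Control} 64, 1985.

\bibitem{Csa76} L.~Csanky.
Fast parallel matrix inversion algorithms. \emph{SIAM J. Comput.} 5, 1976.

\bibitem{Dub11} J.~Dub\'edat.
Exact bosonization of the Ising model. arXiv:1112.4399, 2011.

\bibitem{GJ09} G.~Grimmett and S.~Janson.
Random even graphs. \emph{Electron. J. Combin.} 16, 2009.

\bibitem{JVV86} M.~Jerrum, L.~Valiant, and V.~Vazirani.
Random generation of combinatorial structures from a uniform distribution.
\emph{Theoret. Comput. Sci.} 43, 1986.

\bibitem{KR87} R.~Karp and M.~Rabin.
Efficient randomized pattern-matching algorithms.
\emph{IBM J. Res. Develop.} 31, 1987.

\bibitem{Kas67} P.~Kasteleyn.
Graph theory and crystal physics.
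In \emph{Graph Theory and Theoretical Physics}, Academic Press, 1967.

\bibitem{KM09} J.~Kelner and A.~M\k{a}dry.
Faster generation of random spanning trees. \emph{FOCS}, 2009.

\bibitem{KPW00} R.~Kenyon, J.~Propp, and D.~Wilson.
Trees and matchings. \emph{Electron. J. Combin.} 7, 2000.

\bibitem{KS04} R.~Kenyon and S.~Sheffield.
Dimers, tilings and trees. \emph{J. Combin. Theory Ser. B} 92, 2004.
arXiv:math/0310195.

\bibitem{MSV04} M.~Mahajan, P.~R.~Subramanya, and V.~Vinay.
The combinatorial approach yields an NC algorithm for computing Pfaffians.
\emph{Discrete Appl. Math.} 143, 2004.

\bibitem{MVV87} K.~Mulmuley, U.~Vazirani, and V.~Vazirani.
Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.

\bibitem{Rei08} O.~Reingold.
Undirected connectivity in log-space. \emph{J. ACM} 55, 2008.

\bibitem{Ten95} S.-H.~Teng.
Independent sets versus perfect matchings.
\emph{Theoret. Comput. Sci.} 145, 1995.

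\bibitem{Tut48} W.~Tutte.
The dissection of equilateral triangles into equilateral triangles.
\emph{Proc. Cambridge Philos. Soc.} 44, 1948.

\end{thebibliography}
\end{document}
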